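\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\tr}{{\rm tr}}
\newcommand{\mL}{{\mathcal L}}
\newcommand{\mH}{{\mathcal H}}
\newcommand{\mC}{\mathbb C}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Rc}{\check R}
\newcommand{\pf}{\noindent\underline{\em Proof.} }
\newtheorem{predl}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theor}{Theorem}

\begin{document}

\begin{center}
{\Large\bf Thermodynamics of the Heisenberg chain without the string hypothesis:\\[3mm]
IRF-Vertex relations and Takahashi-Suzuki equations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that, at every temperature, the free energy of the spin-1/2 XYZ chain is given by the
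thermodynamic Bethe ansatz equations of Gaudin, Takahashi and Suzuki. The same is proved for the XXZ and
XXX chains in a longitudinal field. First, the IRF-Vertex transformation is used to show that the fused
$R$-matrices entering these equations are unitary. This gives positivity, and then zero-free strips, for the
dominant eigenvalues of the fused quantum transfer matrices. Next, we derive the equations and show that their
solution is unique. As an application we obtain the $T^2$ term in the free energy of the
isotropic antiferromagnet.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\paragraph{Heisenberg chain.} Let $V=\mC^2$ and let $P$ be the permutation in $V\otimes V$.
Baxter's $R$-matrix \cite{Bbook} has the form
\begin{equation}\label{R}
R(u)=\begin{pmatrix}a&0&0&d\\0&b&c&0\\0&c&b&0\\d&0&0&a\end{pmatrix},\qquad \Rc(u)=PR(u)\,.
\end{equation}
We treat four parametrizations together. Each involves an odd function $[u]$, a period $K\le\infty$ and a
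parameter $0<\eta<K/2$. In the {\em XYZ case} $K$ is finite,
\begin{equation}\label{theta}
\vartheta_0(u)=\sum_{m\in\mZ}(-1)^m e^{-(u-2mK)^2/2K},\qquad \vartheta_1(u)=\vartheta_0(u-K)\,,\qquad
[u]=\vartheta_0(u)\vartheta_1(u)\,,
\end{equation}
and $a,b,c,d$ are equal to $\vartheta_i(\eta)\vartheta_j(u)\vartheta_k(u+\eta)/\vartheta_0(0)$ with
$ijk=001,\,010,\,100,\,111$ respectively. In the three {\em six-vertex cases}
\begin{equation}\label{six}
a=[u+\eta]\,,\quad b=[u]\,,\quad c=[\eta]\,,\quad d=0\,,
\end{equation}
where either $[u]=\sin u$ and $K=\pi$, or $[u]=\sinh u$ and $K=\infty$, or $[u]=u$ and $K=\infty$.

The Hamiltonian of the periodic chain is
\begin{equation}\label{H}
H_L=\frac1{[\eta]}\sum_{j=1}^L\Rc'_{j,j+1}(0)=\sum_{j=1}^L\Big(J_0+J_x\sigma^x_j\sigma^x_{j+1}
+J_y\sigma^y_j\sigma^y_{j+1}+J_z\sigma^z_j\sigma^z_{j+1}\Big)\,.
\end{equation}
Its free energy per site is $-p/\beta$, where
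\begin{equation}\label{p}
p(\beta,h)=\lim_{L\to\infty}\frac1L\log\tr\exp\Big(-\beta H_L+h\sum_j\sigma^z_j\Big)\,.
\end{equation}
Here $\beta$ and $h$ are real numbers of either sign, and $h=0$ in the XYZ case. Up to a common factor,
the XYZ case gives all couplings $J_z>J_x>J_y>0$ (see the Appendix), and the six-vertex cases give all positive
couplings with $J_x=J_y$. Rotations of the spins permute the couplings, and rotations on one sublattice change
two of their signs. Thus every chain with $J_xJ_yJ_z\neq0$ is covered, ferromagnetic or antiferromagnetic.
The remaining chains reduce to free fermions \cite{LSM}.

\paragraph{Takahashi-Suzuki equations.} These equations are built on the continued fraction of $K/\eta$, which we encode
by the subtractive Euclidean algorithm. Define vectors $\gamma_j=(N_j,k_j)\in\mZ^2$ for
$j\in\{*,0,1,2,\dots\}$ as follows. Put $\gamma_*=(1,0)$ and $\gamma_0=(1,1)$. Every index $j\ge1$ has two parents
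$j',j''$, starting from $1'=*$ and $1''=0$, and
\begin{equation}\label{gam}
\gamma_j=\gamma_{j'}+\gamma_{j''}\,,\qquad e_j=|N_j\eta-k_jK|\,,\qquad w_j=|N_{j'}\eta-k_{j'}K|\,,\qquad n_j=N_{j''}\,.
\end{equation}
Thus $w_1=\eta$ and $e_1=K-2\eta$. Call $j\geq 1$ {\em turning} if $e_j<w_j$. The parents of $j+1$, and the resulting values of
$w_{j+1}$ and $e_{j+1}$, are
\begin{equation}\label{euclid}
\begin{array}{lllll}
(j+1)'=j',&(j+1)''=j,& w_{j+1}=w_j,& e_{j+1}=e_j-w_j&\hbox{if $j$ is not turning},\\[1mm]
(j+1)'=j,&(j+1)''=j',& w_{j+1}=e_j,& e_{j+1}=w_j-e_j&\hbox{if $j$ is turning}.
\end{array}
\end{equation}
The numbers $n_j$ are the string lengths of \cite{TS}, and they tend to infinity. For $K=\infty$ there are no turning indices, and
$\gamma_j=(j+1,1)$, $w_j=\eta$, $n_j=j$.

For $|r|\le w$ let $Q_{r,w}$ be the operator on bounded functions on $\mathbb R$ with the Fourier multiplier
$\cosh(r\omega/2)/\cosh(w\omega/2)$. It is the convolution with a probability measure. Put
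\begin{equation}\label{kern}
s_w*f=\tfrac12\,Q_{0,w}f\,,\qquad
d_j*f=\left\{\begin{array}{ll}\frac12\,Q_{0,e_j}Q_{w_j-e_j,w_j}f&\hbox{if $j$ is turning},\\[1mm] 0&\hbox{otherwise},\end{array}\right.
\end{equation}
so that $s_w(x)=1/(2w\cosh(\pi x/w))$ for $w>0$. The unknowns are positive bounded continuous functions $Y_j(x)$,
$j\ge1$. With $\mL_j=\log(1+Y_j)$ and $\mL_0=0$, the equations with a source $\varphi$ read
\begin{equation}\label{TS}
\log Y_j=\delta_{j1}\,\varphi\pm s_{w_j}*\mL_{j-1}+d_j*\mL_j+s_{w_{j+1}}*\mL_{j+1}\,,
\end{equation}
where the minus sign is taken exactly when $j-1$ is turning. They are supplemented by the condition
\begin{equation}\label{bc}
\lim_{j\to\infty}\ \sup_x\Big|\frac{\mL_j(x)}{n_j}-2|h|\Big|=0\,.
\end{equation}
The physical source is $\varphi=-\beta\varepsilon$. Here $\varepsilon(x)=2\pi\sum_m s_\eta(x-x_m)$, and $ix_m$ runs over the
imaginary zeros of $[u]$: $x_m\in\pi\mZ$ in the XYZ and $\sinh$ cases, and $x_m=0$ otherwise. The prediction for (\ref{p}) is
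\begin{equation}\label{answer}
p(\beta,h)=\int_{\mathbb R}s_\eta(x)\Big(\beta\rho_1(x)-\beta\rho_3(x)+\log\big(1+Y_1(x)\big)\Big)dx\,,\qquad
\rho_m(x)=\re\frac{[u]'}{[u]}\Big|_{u=m\eta/2+ix}\,.
\end{equation}

\paragraph{String hypothesis and quantum transfer matrix.} Formulae (\ref{TS})--(\ref{answer}) were found in 1971--72 by
Takahashi \cite{T} for the XXX chain, by Gaudin \cite{G} for the easy-axis XXZ chain, and by Takahashi and Suzuki \cite{TS}
in the remaining cases. They follow the method of Yang and Yang \cite{YY}, which for the repulsive Bose gas was made rigorous in
\cite{DLP}. For spin chains the method assumes that Bethe roots form strings. This hypothesis is not
literally true \cite{EKS}.

A second approach uses the quantum transfer matrix \cite{Suz,Kl,DdV}. In \cite{Kl92,KSS,TSK} equations of type (\ref{TS}) were
derived from the fusion relations, under the assumption that the dominant eigenvalues have no zeros in certain strips. This
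assumption was supported by numerical evidence. G\"ohmann, Goomanee, Kozlowski and Suzuki \cite{GGKS} gave a rigorous treatment of the
quantum transfer matrix of the XXZ chain at sufficiently high temperature. The associated nonlinear integral equations were
analysed at low temperature in \cite{FGK}, and uniqueness for a class of finite systems similar to (\ref{TS}) was proved in
\cite{HR}. We are not aware of a proof of (\ref{answer}) valid at all temperatures for any interacting chain (\ref{H}).

\paragraph{IRF-Vertex transformation.} Our starting point is the method of Atalikov and Zotov \cite{AZ}. They verify a property of a
vertex $R$-matrix on the dynamical side and carry it back by the IRF-Vertex matrix $g(z,q)$. In doing so they use that the
result is independent of $q$, that one spectral parameter can be chosen freely, and that $g$ degenerates at $z=0$.

We apply this scheme to positivity of Hermitian forms. The free parameter is placed on a line where $g$ is proportional to a
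unitary matrix. Unitarity of a fused $R$-matrix of any size then becomes a $2\times2$ calculation, and the residue at $z=0$
removes the dependence on $q$.

Several ingredients of this step are classical. The matrix $g$ is due to Baxter \cite{B73}, and the fused face weights are those
of \cite{DJMO}. Invariant Hermitian forms on these representations were studied by Sklyanin \cite{Skl} and Rosengren \cite{Ros}. For the
XXZ chain, the link between hermiticity and admissible strings appears in \cite{KR}.

\paragraph{Purpose of the paper.} We prove that for all real $\beta$ and $h$ as above the system (\ref{TS})--(\ref{bc}) with
$\varphi=-\beta\varepsilon$ has exactly one solution, and that (\ref{answer}) holds (Theorem \ref{main}). Bethe roots
are not used, and we make no claim about their location.

Section 2 lists the properties of $g(z,q)$. In Section 3 we prove unitarity of the fused $R$-matrices. In Section 4 we interpret
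the fused eigenvalues as partition functions of a chain with a Hermitian impurity. They are therefore positive on a line, and we
deduce that the required strips are free of zeros. Section 5 contains the derivation of the equations, a comparison principle
for their solutions and two examples. Standard facts about $R(u)$ are collected in the Appendix.

\section{Elliptic IRF-Vertex transformation matrix}

In the XYZ case put, for real $q$ and $\alpha=\pm$,
\begin{equation}\label{g}
\psi(u)=\binom{\vartheta_0(u)}{\vartheta_1(u)},\qquad \psi_\alpha(z,q)=\psi(q-\alpha z)\,,\qquad
g(z,q)=\big(\psi_+(z,q),\,\psi_-(z,q)\big)\,.
\end{equation}
We also need the function $\br{q}=\sum_{m\in\mZ}e^{-(q-(m+1/2)K)^2/K}$. It is even, $K$-periodic and positive on the real
line. The following four facts will be used.

1) {\em Determinant}. By the addition theorem, $\det g(z,q)=\kappa\,[z]\br{q}$ with a constant $\kappa>0$.

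2) {\em Degeneration at $z=0$}. Let $\pi_\alpha(z,q)$ be the projector onto $\psi_\alpha$ along $\psi_{-\alpha}$. Then
$\pi_++\pi_-=1$. Since $\psi(q)\ne0$, the projector $\pi_+$ has a simple pole at $z=0$ with a nonzero residue.

3) {\em Orthogonality}. The vector $\psi(u+K)$ is $\psi(u)$ rotated by a right angle. For $\re z=K/2$ we have
$\overline{\psi_\pm}=\psi(q\pm z\mp K)$, and therefore
\begin{equation}\label{gun}
g(z,q)^*g(z,q)=\det g(z,q)\cdot1=\kappa\,[z]\br{q}\cdot 1\,,\qquad \re z=K/2\,.
\end{equation}

4) {\em IRF-Vertex relation} \cite{B73,TF}. Write
$|\alpha\alpha';z_1,z_2\rangle=\psi_\alpha(z_1,q)\otimes\psi_{\alpha'}(z_2,q+\alpha\eta)$ and $u=z_1-z_2$. Then
\begin{equation}\label{irf}
\begin{array}{c}
\displaystyle\Rc(u)\,|\alpha\alpha;z_1,z_2\rangle=[u+\eta]\,|\alpha\alpha;z_2,z_1\rangle\,,\\[2mm]
\displaystyle\Rc(u)\,|\alpha,-\alpha;z_1,z_2\rangle=[\eta]\frac{\br{q-\alpha u}}{\br q}\,|\alpha,-\alpha;z_2,z_1\rangle
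+[u]\frac{\br{q+\alpha\eta}}{\br q}\,|{-\alpha},\alpha;z_2,z_1\rangle\,.
\end{array}
\end{equation}

In the six-vertex cases we set $g=1$ and $\br{\,\cdot\,}=1$, so that $\psi_\pm$ is the standard basis of $V$. Then (\ref{irf})
is just (\ref{six}). In all four cases the Weierstrass identity holds in the form
\begin{equation}\label{W}
[x\pm y]\br{q\pm z}=[x\pm z]\br{q\pm y}+[z\pm y]\br{q\pm x}\,,
\end{equation}
where $[x\pm y]$ stands for $[x+y][x-y]$, and similarly for $\br{\,\cdot\,}$.

\section{IRF-Vertex relations and unitarity of fused $R$-matrices}

\subsection{Fused $R$-matrices in the IRF basis}

Let $\Omega\in V\otimes V$ be the antisymmetric vector. It satisfies $(1\otimes A)\Omega=(\sigma^yA^t\sigma^y\otimes1)\Omega$
for every matrix $A$. Hence (\ref{A1}) implies
\begin{equation}\label{qdet}
R_{10}(u)R_{20}(u-\eta)\,\Omega_{12}=[u+\eta][u-\eta]\,\Omega_{12}\,.
\end{equation}
For $n\ge2$ put $u_i=y+(n/2-i)\eta$. By (\ref{qdet}), the product $R_{10}(u_1)\cdots R_{n-1,0}(u_{n-1})$ descends from
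$V^{\otimes(n-1)}\otimes V$ to $V_n\otimes V$, where $V_n=S^{n-1}V$ has dimension $n$. Let $R^{(n)}(y)$ be the induced operator
divided by $[u_1]\cdots[u_{n-2}]$. Thus $R^{(2)}=R$. We also put $R^{(1)}(y)=[y+\eta/2]$. Applying (\ref{A1}) to each
factor, we find
\begin{equation}\label{qdetn}
R^{(n)}(y)\;\sigma^yR^{(n)}(y-\eta)^t\sigma^y=[y+n\eta/2]\,[y-n\eta/2]\,,
\end{equation}
where $\sigma^y$ and the transposition refer to the factor $V$.

Write $y=z-z_0$ and $z_i=z+(n/2-i)\eta$. To a path $q_0=q$, $q_i=q_{i-1}+\alpha_i\eta$ attach the vector
$\bigotimes_{i=1}^{n-1}\psi_{\alpha_i}(z_i,q_{i-1})$. Its image in $V_n$ depends only on the numbers $\mu,\nu$ of plus and minus
steps. In the XYZ case the image is
\begin{equation}\label{Phi}
\Phi_q^{\mu,\nu}=\prod_{i=0}^{\mu-1}\psi(q-z_1+2i\eta)\prod_{i=0}^{\nu-1}\psi(q+z_1-2i\eta)\,,
\end{equation}
and in the six-vertex cases it is $\Phi^{\mu,\nu}_q=\psi_+^\mu\psi_-^\nu$. If all $[z_i]\ne0$, the path vectors form a basis of
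$V^{\otimes(n-1)}$ by property 1). Then the $n$ vectors $\Phi_q^{\mu,\nu}$ with $\mu+\nu=n-1$ form a basis of $V_n$.

Now let $\mu+\nu=n$, $\delta=(\mu-\nu)\eta/2$, $q'=q+2\delta$ and
$$
\begin{array}{ll}
\xi_+=\Phi_q^{\mu-1,\nu}\otimes\psi_+(z_0,q'-\eta)\,,\qquad&\zeta_+=\Phi_{q+\eta}^{\mu-1,\nu}\otimes\psi_+(z_0,q)\,,\\[1mm]
\xi_-=\Phi_q^{\mu,\nu-1}\otimes\psi_-(z_0,q'+\eta)\,,&\zeta_-=\Phi_{q-\eta}^{\mu,\nu-1}\otimes\psi_-(z_0,q)\,.
\end{array}
$$
Vectors with a negative upper index are omitted.

\begin{predl}\label{block}
The fused $R$-matrix acts on these vectors by
\begin{equation}\label{bl}
\begin{array}{l}
\br q\,R^{(n)}(y)\,\xi_+=[y+\delta]\br{q-\nu\eta}\,\zeta_++[\nu\eta]\br{q+\delta+y}\,\zeta_-\,,\\[1mm]
\br q\,R^{(n)}(y)\,\xi_-=[\mu\eta]\br{q+\delta-y}\,\zeta_++[y-\delta]\br{q+\mu\eta}\,\zeta_-\,.
\end{array}
\end{equation}
In particular, $R^{(n)}(y)$ is an entire function.
\end{predl}

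\pf Represent $\Phi_q^{\mu-1,\nu}$ by the path whose minus steps come first. Move the step with parameter $z_0$ to the left
using (\ref{irf}). Passing the plus steps gives the factor $\prod_{i=\nu+1}^{n-1}[u_i+\eta]=\prod_{i=\nu}^{n-2}[u_i]$. This settles
the case $\nu=0$. For $\nu\geq1$, passing the minus steps produces $\zeta_+$ and $\zeta_-$ with the coefficients
$$
\frac{\br{q-\nu\eta}}{\br q}\prod_{i=1}^{\nu}[u_i]\qquad\hbox{and}\qquad
\frac{[\nu\eta]\br{q+u_\nu}}{\br q}\prod_{i=1}^{\nu-1}[u_i]\,.
$$
The first coefficient is a telescoping product. The second follows by induction on $\nu$. Indeed, after the first step of the path is
separated, the induction step becomes
$$
[u_1][\nu\eta]\br{q+u_\nu}\br{q-\eta}=[u_1+\eta][(\nu-1)\eta]\br{q+u_\nu-\eta}\br q+[\eta][u_\nu]\br{q+u_1}\br{q-\nu\eta}\,.
$$
This is (\ref{W}) with $(x,y,z,q)$ replaced by $(\lambda+\nu\eta,\lambda,\lambda+\eta,q+\lambda)$, where $\lambda=(u_1-\nu\eta)/2$.
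Since $u_\nu=y+\delta$, we get the first line of (\ref{bl}). The second line follows by exchanging plus and minus.
Near any given $y$ one can choose $z$ so that the vectors $\xi_\pm$ form a basis. Hence $R^{(n)}$ has no poles. $\blacksquare$

\subsection{Unitarity}

Let $k$ be an integer ($k=1$ if $K=\infty$) and suppose that
\begin{equation}\label{adm}
(-1)^{k-1}[\mu\eta]\,[(n-\mu)\eta]>0\qquad\hbox{for }0<\mu<n\,.
\end{equation}
Denote by $\ell_k$ the line $\re y=(k-1)K/2$. For $K=\infty$ the quantity $(k-1)K$ is read as zero. On $\ell_k$ we have, for real $x$,
\begin{equation}\label{conj}
\overline{[x+y]}=(-1)^{k-1}[x-y]\,,\qquad \overline{\br{x+y}}=\br{x-y}\,.
\end{equation}
In the XYZ case fix $z=kK/2+i\pi/2$ and let $z_0$ run over the line $\re z_0=K/2$. Then all $[z_i]\ne0$, the parameter $y$
runs over $\ell_k$, and (\ref{gun}) applies to $z_0$.

Let $(\,,)_q$ be the scalar product on $V_n$ in which the basis $\Phi_q^{\mu,\nu}$ is orthogonal, with the squared norms
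\begin{equation}\label{norms}
{\mathcal N}_q^{\mu,\nu}=\frac{\Pi_q^{\mu,\nu}}{\br{q+(\mu-\nu)\eta}}\,,\qquad
\Pi_q^{\mu,\nu}=\prod_{i=1}^\mu\big|[i\eta]\big|\;\prod_{i=1}^\nu\big|[i\eta]\big|\prod_{i=-\nu}^{\mu}\br{q+i\eta}\,.
\end{equation}
Its inverse Gram matrix in the monomial basis is $G_q=\sum\Phi_q^{\mu,\nu}(\Phi_q^{\mu,\nu})^*/{\mathcal N}_q^{\mu,\nu}>0$. Here
and in the next statement the star denotes the conjugate transpose in the monomial basis.

\begin{predl}\label{unq}
For $y\in\ell_k$
\begin{equation}\label{RGR}
R^{(n)}(y)\,(G_q\otimes1)\,R^{(n)}(y)^*=\big|[y+n\eta/2]\big|^2\sum_{\alpha=\pm}G_{q+\alpha\eta}\otimes\pi_\alpha(z_0,q)\,.
\end{equation}
\end{predl}

\pf Use on the source and on the target the scalar products with the inverse Gram matrices $G_q\otimes1$ and
$\sum_\alpha G_{q+\alpha\eta}\otimes\pi_\alpha$. By (\ref{gun}), the vectors $\xi_\pm$ with all possible $\mu$ form an orthogonal
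basis of the source, and the vectors $\zeta_\pm$ form an orthogonal basis of the target. We must show that
$R^{(n)}(y)/[y+n\eta/2]$ is an isometry.

If $\nu=0$ or $\mu=0$, the block (\ref{bl}) is the number $[y+n\eta/2]$ and the two norms coincide. Let $\mu,\nu\ge1$. Up to a common
factor, the squared norms of $\xi_+,\xi_-,\zeta_+,\zeta_-$ are
$$
\frac1{|[\mu\eta]|\br{q+\mu\eta}}\,,\quad\frac1{|[\nu\eta]|\br{q-\nu\eta}}\,,\quad
\frac{\br q}{|[\mu\eta]|\br{q-\nu\eta}\br{q'}}\,,\quad\frac{\br q}{|[\nu\eta]|\br{q+\mu\eta}\br{q'}}\,.
$$
By (\ref{bl}) and (\ref{conj}), the scalar product of the images of $\xi_+$ and $\xi_-$ is proportional to
$(-1)^{k-1}{\rm sgn}[\mu\eta]-{\rm sgn}[\nu\eta]$. It vanishes by (\ref{adm}). For both signs,
$$
\frac{\|R^{(n)}(y)\xi_\pm\|^2}{\|\xi_\pm\|^2}=(-1)^{k-1}\,
\frac{[\delta+y][\delta-y]\br{q+\mu\eta}\br{q-\nu\eta}+[\mu\eta][\nu\eta]\br{q+\delta+y}\br{q+\delta-y}}{\br q\br{q'}}\,.
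$$
Apply (\ref{W}) with $(x,y,z,q)$ replaced by $(n\eta/2,y,\delta,q+\delta)$. The ratio becomes
$(-1)^{k-1}[n\eta/2+y][n\eta/2-y]=|[y+n\eta/2]|^2$. $\blacksquare$

\begin{predl}\label{indep}
The matrix $G_q$ does not depend on $q$.
\end{predl}

\pf Only the XYZ case needs a proof. On $\ell_k$ the matrix $R^{(n)}(y)^*$ is the transpose of $R^{(n)}((k-1)K-y)$, and
$|[y+n\eta/2]|^2=(-1)^{k-1}[n\eta/2+y][n\eta/2-y]$. After these substitutions both sides of (\ref{RGR}) are meromorphic in
$z_0$, while $G_q$ does not involve $z_0$. So the identity holds for all complex $z_0$.

Take the residue at $z_0=0$. The left side is entire, and the scalar factor on the right is nonzero because $\im z=\pi/2$.
Property 2) gives $G_{q+\eta}=G_{q-\eta}$. Also, $G_q$ is continuous and $2K$-periodic. It is therefore constant when $\eta/K$ is
irrational. Condition (\ref{adm}) is open in $\eta$, so the general case follows by continuity. $\blacksquare$

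These two propositions yield the following result.

\begin{theor}\label{unit}
Assume (\ref{adm}). Then $V_n$ carries a positive scalar product such that $R^{(n)}(y)/[y+n\eta/2]$ is unitary for all
$y\in\ell_k$. In the six-vertex cases the monomials are orthogonal. If $R^{(n)}$ is viewed as a $2\times2$ matrix of operators
on $V_n$, then for all complex $y$
\begin{equation}\label{adj}
\big(R^{(n)}(y)_{\alpha\alpha'}\big)^\dagger=(-1)^k\Big(\sigma^yR^{(n)}\big((k-1)K-\bar y-\eta\big)\sigma^y\Big)_{\alpha\alpha'}\,.
\end{equation}
\end{theor}
On $\ell_k$, formula (\ref{adj}) follows by comparing unitarity with (\ref{qdetn}). Both sides are antiholomorphic in $y$, so it holds
everywhere.

We also need an estimate which is uniform in $n$.

\begin{lemma}\label{lip}
Assume (\ref{adm}) and, if $K<\infty$, that $|n\eta-kK|\le K-\eta$. Let $y\in\ell_k$, with $|\im y|\le\pi$ in the XYZ case. Then for
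$-1\le\tau\le1$
\begin{equation}
\|R^{(n)}(y-\tau)-R^{(n)}(y)\|\le C\,|\tau|\;\big|[y+n\eta/2]\big|\,,
\end{equation}
where $C$ is independent of $n,k,y$ and is locally bounded in $\eta$.
\end{lemma}

\pf The real part of $y+n\eta/2$ is at distance at least $\eta/2$ from the real zeros of $[u]$. In the six-vertex cases the
difference is a diagonal matrix by (\ref{bl}). Its entries are $[y-\tau+\delta]-[y+\delta]$ with $|\delta|\le n\eta/2$, and the
bound follows from the mean value inequality.

In the XYZ case $|[y+n\eta/2]|$ is bounded below, so by Cauchy's estimate it suffices to bound $\|R^{(n)}\|$ on horizontal strips.
By (\ref{A2}), the function $\|R^{(n)}(y)\|e^{-(\im y)^2/K}$ has periods $K$ and $i\pi$. On the lines $\ell_k+K\mZ$ it is bounded
independently of $n$, by unitarity. Let $y_0$ be the real point of $\ell_k$. The maximum principle for
$e^{(y-y_0)^2/K}R^{(n)}(y)$ between $\ell_k$ and $\ell_k+K$ gives the required bound. $\blacksquare$

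\begin{lemma}\label{farey}
Let $j\ge1$ and $(n,k)=\gamma_j$. The assumptions of Lemma \ref{lip} hold either for $\eta$ itself or for values arbitrarily close to $\eta$.
\end{lemma}

\pf For $K=\infty$ this is clear. Otherwise (\ref{euclid}) shows that $e_j+w_j$ does not increase and that $e_j<e_1+w_1=K-\eta$.
By induction, $\gamma_{j'},\gamma_{j''}$ form a basis of $\mZ^2$, and $\eta/K$ lies in the closed interval with the endpoints
$k_{j'}/N_{j'}$ and $k_{j''}/N_{j''}$. If $\eta/K$ is an endpoint, move it slightly inside. The interior contains $k/n$ and contains no
fraction with a denominator less than $n$. Therefore $[\mu\eta]\neq0$ and $\lfloor\mu\eta/K\rfloor=\lfloor\mu k/n\rfloor$ for
$0<\mu<n$. Now (\ref{adm}) follows from ${\rm sgn}[\mu\eta]=(-1)^{\lfloor\mu\eta/K\rfloor}$ and
$\lfloor\mu k/n\rfloor+\lfloor(n-\mu)k/n\rfloor=k-1$. $\blacksquare$

\section{Quantum transfer matrices and zeros of their eigenvalues}

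\subsection{Functional relations}

Fix an even number $M$ and a real $\tau$ with $|\tau|<\eta/2$. Later we take $\tau=\beta/2M$. The fused quantum transfer
matrices act on $V^{\otimes2M}$:
\begin{equation}\label{Tn}
T_n(v)=\tr_{a}\Big(R^{(n)}_{a,2M}(v-\tau)R^{(n)}_{a,2M-1}(v+\tau-\eta)\cdots R^{(n)}_{a2}(v-\tau)R^{(n)}_{a1}(v+\tau-\eta)\,e^{hS_a}\Big)\,.
\end{equation}
Here the auxiliary space $a$ is $V_n$, and $S\,\psi_+^\mu\psi_-^\nu=(\mu-\nu)\psi_+^\mu\psi_-^\nu$ in the six-vertex cases. Put
$\chi_n=\tr\, e^{hS}=\sinh nh/\sinh h$, with $\chi_n=n$ for $h=0$. The operators $T_2(v)$ commute by the Yang-Baxter equation. They
preserve the subspace $\mH$ defined by $\prod_i\sigma_i^z=1$ in the XYZ case and by $\sum_i\sigma^z_i=0$ in the six-vertex cases.

The next statement is the standard fusion hierarchy (see \cite{KR,KSS}). We prove it in order to fix the normalization.

\begin{predl}\label{fus}
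All $T_n(v)$ commute and preserve $\mH$. For $n>m\ge1$
\begin{equation}\label{Pl}
T_n\big(v+\tfrac{m\eta}2\big)T_n\big(v-\tfrac{m\eta}2\big)=T_{n+m}(v)T_{n-m}(v)+T_m\big(v+\tfrac{n\eta}2\big)T_m\big(v-\tfrac{n\eta}2\big)\,.
\end{equation}
\end{predl}

\pf Take a generic $x_0$ and put $x_i=x_0+i\eta$. Write $(i|l)=T_{i-l}(\frac12(x_i+x_l))$ for integers $i>l$, and $(l|l)=0$. By
(\ref{qdet}), the auxiliary space $V\otimes V_n$ has the invariant subspace $\Omega\otimes V_{n-1}$ with the quotient $V_{n+1}$.
Taking traces and cancelling the normalization factors, we find that $X_i=(i|l)$ satisfies
\begin{equation}\label{rec}
(i+1|i-1)\,X_i=(i|i-1)\,X_{i+1}+(i+1|i)\,X_{i-1}\,,\qquad i>l\,.
\end{equation}
The coefficients $(i+1|i)$ are nonzero scalars. Hence $T_n$ is a polynomial in the operators $T_2$, which proves the first claim.

For two solutions $X,\tilde X$ of (\ref{rec}), the ratio $(X_{i+1}\tilde X_i-X_i\tilde X_{i+1})/(i+1|i)$ is independent of $i$.
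Choose them so that it equals $1$. Comparing initial values gives $(i|l)=X_i\tilde X_l-X_l\tilde X_i$. Now (\ref{Pl}) is the
Pl\"ucker relation for the four points $v\pm(n+m)\eta/2$ and $v\pm(n-m)\eta/2$. $\blacksquare$

\subsection{The dominant eigenvalue}

On a ring with an even number $N$ of sites, put
$$B_1(x)=\prod_{i\ \rm odd}\Rc_{i-1,i}(x)\,,\qquad B_2(x)=\prod_{i\ \rm even}\Rc_{i-1,i}(x)\,,$$
and let $U$ be the cyclic shift. Let $A_a$ act on the auxiliary space $V$ and possibly on one more space outside the ring. Then
\begin{equation}\label{brick}
\begin{array}{l}
\tr_a\big(R_{aN}(0)R_{a,N-1}(x)\cdots R_{a2}(0)R_{a1}(x)A_a\big)=[\eta]^{N/2}\,U\,B_1(x)\,A_N\,,\\[1mm]
\tr_a\big(R_{aN}(x)R_{a,N-1}(0)\cdots R_{a2}(x)R_{a1}(0)A_a\big)=[\eta]^{N/2}\,U\,A_N\,B_2(x)\,.
\end{array}
\end{equation}
These well-known identities follow from $R(0)=[\eta]P$, $\Rc_{ai}P_{a,i-1}=P_{a,i-1}\Rc_{i-1,i}$ and $\tr_a(P_{aN}O_a)=O_N$.

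\begin{predl}\label{PF}
The operator $W=T_2(-\tau)T_2(\tau)$ on $\mH$ has an algebraically simple positive eigenvalue which exceeds the moduli of all
the other eigenvalues. At $\tau=0$ the eigenvalue of $T_n(v)$ on the corresponding eigenvector is $\chi_n([v+n\eta/2][v-n\eta/2])^M$.
\end{predl}

\pf Apply (\ref{brick}) with $N=2M$ to $T_2(\tau)$ and, after the crossing relation (\ref{A1}), to the transpose of $T_2(-\tau)$. This gives
$$
W=[\eta]^{2M}B_2(2\tau-\eta)\,e^{-h\sigma^z_{2M}}B_1(2\tau-\eta)\,e^{h\sigma^z_{2M}}\,.
$$
For $\tau\ne0$ the weights $a,b,c,d$ at $2\tau-\eta$ have the signs ${\rm sgn}\,\tau,-,+,-{\rm sgn}\,\tau$, except that $d=0$ in
the six-vertex cases. Conjugation by $\sigma^z$ on the odd sites changes the signs of $b$ and $d$. If $\tau<0$, we also multiply each
factor $\Rc$ by $-\sigma^z\otimes\sigma^z$. This changes the signs of $a$ and $d$, and it does not change $B_1,B_2$ on $\mH$
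because $M$ is even.

Now all factors are nonnegative and have positive diagonals. They exchange any two neighbouring spins, and in the XYZ case they also
flip any neighbouring pair. These moves connect all basis vectors of $\mH$. So the matrix is primitive, and the Perron-Frobenius
theorem applies.

For $\tau=0$ we have $\Rc(-\eta)=[\eta](1-P)$, so the image of $W$ lies in the span of $\Omega^{\otimes M}$. By (\ref{qdetn}) this vector
has the stated eigenvalues. In particular, its $W$-eigenvalue is positive. $\blacksquare$

Define $\Lambda_n(v)$ as the eigenvalue of $T_n(v)$ on the dominant eigenvector, divided by $([v+n\eta/2][v-n\eta/2])^M$. It depends
continuously on $\tau$ and $\eta$, and it equals $\chi_n$ at $\tau=0$. For example,
\begin{equation}\label{L1}
\Lambda_1(v)=\Big(\frac{[v+\eta/2-\tau]\,[v-\eta/2+\tau]}{[v+\eta/2]\,[v-\eta/2]}\Big)^M.
\end{equation}
The normalization divides $(i|l)$ by $([x_i][x_l])^M$, so the functions $\Lambda_n$ still satisfy (\ref{Pl}) and (\ref{rec}).
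They have the following further properties.
\begin{itemize}
\item If $K<\infty$, then $\Lambda_n$ is $K$-periodic.
\item In the XYZ and $\sinh$ cases, $\Lambda_n$ is $i\pi$-periodic.
\item In the other two cases, $\Lambda_n(v)\to\chi_n$ as $|\im v|\to\infty$, uniformly for bounded $\re v$ and $\tau$.
\end{itemize}
By (\ref{rec}) it is enough to check these for $n\le2$. The periodicity follows from the Appendix. For the limit, note that
$R(u)/[u]$ tends to $1$ or to $e^{\mp i\eta(1+\sigma^z\otimes\sigma^z)/2}$, and that $\sum_i\sigma_i^z=0$ on $\mH$.

\subsection{Positivity}

For $j\in\{*,0,1,\dots\}$ put
\begin{equation}\label{F}
F_j(v)=\Lambda_{N_j}\big(v+(k_j-1)K/2\big)\,.
\end{equation}

\begin{predl}\label{pos}
There are $\tau_0>0$ and $C$, independent of $j\ge1$ and $M$, such that for $|\tau|\le\tau_0$ and real $x$ the number $F_j(ix)$ is real and
\begin{equation}\label{posb}
e^{-CM|\tau|}\le F_j(ix)/\chi_{N_j}\le e^{CM|\tau|}\,.
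\end{equation}
\end{predl}

\pf Let $(n,k)=\gamma_j$ and $v=(k-1)K/2+ix$. By Lemma \ref{farey}, continuity in $\eta$ and periodicity in $x$, we may assume
that Theorem \ref{unit} and Lemma \ref{lip} apply at $y=v$. For even $L$ consider $\tr_{\mH}(W^{L/2}T_n(v))$. The projector
onto $\mH$ is the average of $\Gamma^{\otimes2M}$ over $\Gamma=e^{i\theta\sigma^z}$, with $\theta\in\{0,\pi/2\}$ in the XYZ case
and $\theta\in[0,2\pi]$ otherwise.

For fixed $\Gamma$, first take the traces over the $2M$ sites. What remains is
$\tr\big((X\tilde X)^Me^{hS_{\rm tot}}\big)$ over $V^{\otimes L}\otimes V_n$, where $S_{\rm tot}$ is the sum of $S$ over all factors. With $v_i=(-1)^i\tau$,
$$
\begin{array}{l}
X=\tr_V\big(R_L(v_L-\tau)\cdots R_1(v_1-\tau)\,R^{(n)}(v-\tau)\,\Gamma\big)\,,\\[1mm]
\tilde X=\tr_V\big(R_L(v_L+\tau-\eta)\cdots R_1(v_1+\tau-\eta)\,R^{(n)}(v+\tau-\eta)\,\Gamma\big)\,.
\end{array}
$$
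Use (\ref{adj}) for $R^{(n)}$, the crossing relation for $R$, and $\bar\Gamma=\sigma^y\Gamma\sigma^y$. They show that
$\pm\tilde X^\dagger$ is obtained from $X$ by the substitution $v_i\to-v_i$. Both lines of (\ref{brick}) now apply, with the same
operator $A=R^{(n)}(v-\tau)\Gamma$ acting on $V_n$ and on the site $L$. Since $M$ is even, we get
\begin{equation}\label{imp}
\tr\big((X\tilde X)^Me^{hS_{\rm tot}}\big)=[\eta]^{2ML}\;\tr\Big(e^{hS_{\rm tot}}\big(\hat B_2\,A^\dagger\hat B_1A\big)^M\Big)\,.
\end{equation}
Here $\hat B_1,\hat B_2$ are the products $B_1,B_2$ built from the factors $\hat R=\Rc(-2\tau)/[\eta]=1+O(\tau)$. These factors are
Hermitian, and they are positive for small $\tau$.

The operator $A^\dagger\hat B_1A$ is the tensor product of $A^\dagger\hat R_{L,1}A$ and the remaining factors of $\hat B_1$. By
Theorem \ref{unit} and Lemma \ref{lip},
$$
e^{-C_1|\tau|}\le\frac{A^\dagger\hat R_{L,1}A}{|[v+n\eta/2]|^2}\le e^{C_1|\tau|}
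$$
for $|\tau|\le\tau_0$, with uniform constants. The operator $e^{hS_{\rm tot}}$ is positive and commutes with all the factors, so
its $M$-th root can be absorbed into $\hat B_2$. For positive $D$ and $D'$, the trace $\tr(DD')^M=\tr(D^{1/2}D'D^{1/2})^M$ increases with $D'$.
Therefore
\begin{equation}\label{imp2}
\tr_\mH\big(W^{L/2}T_n(v)\big)=[\eta]^{2ML}Z_{L,M}\;\chi_n\big|[v+n\eta/2]\big|^{2M}e^{O(M\tau)}
\end{equation}
with a real exponent. Here $Z_{L,M}=\tr\big(e^{h\sum\sigma^z}(\hat B_2\hat B_1')^M\big)$ is a trace over $V^{\otimes L}$, and $\hat B_1'$
is $\hat B_1$ without the factor $\hat R_{L,1}$. The same argument with $A=\Gamma$ gives
\begin{equation}\label{imp3}
\tr_\mH W^{L/2}=[\eta]^{2ML}Z_{L,M}\;e^{O(M\tau)}\,.
\end{equation}
Divide (\ref{imp2}) by (\ref{imp3}) and let $L\to\infty$. Proposition \ref{PF} and (\ref{conj}) give (\ref{posb}). $\blacksquare$

The same monotonicity justifies the exchange of the Trotter and thermodynamic limits at every temperature.

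\begin{predl}\label{trot}
With $\tau=\beta/2M$ we have $p(\beta,h)=\lim_{M\to\infty}\frac12\log\big(\Lambda_2(\tau)\Lambda_2(-\tau)\big)$.
\end{predl}

\pf Since $([\eta+\tau][\eta-\tau]/[\eta]^2)^M\to1$, formula (\ref{imp3}) shows that the expression under the limit is
$\lim_L L^{-1}\log Z_{L,M}+o(1)$. Let $L_0$ be even and divide $L$. Remove from $\hat B_1'$ one factor in every $L_0$ sites. By
monotonicity,
$$\big|L^{-1}\log Z_{L,M}-L_0^{-1}\log Z_{L_0,M}\big|\le C|\beta|/L_0$$
uniformly in $L$ and large $M$. As $M\to\infty$, the Lie product formula shows that $Z_{L_0,M}$ tends to the partition function
of the open chain of length $L_0$. It remains to let $L_0\to\infty$. $\blacksquare$

\subsection{Zero-free strips}

In (\ref{Pl}) take $n=N_j$ and $m=N_{j'}$, and shift $v$ by $(k_j+k_{j'}-1)K/2$. By $K$-periodicity we obtain, for $j\ge1$,
\begin{equation}\label{Fsys}
F_j\big(v+\tfrac{w_j}2\big)F_j\big(v-\tfrac{w_j}2\big)=F_{j+1}(v)F_{j''}(v)+F_{j'}\big(v+\tfrac{e_j}2\big)F_{j'}\big(v-\tfrac{e_j}2\big)\,.
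\end{equation}
It follows from (\ref{euclid}) that
\begin{equation}\label{nest}
e_j+w_j\le w_{j'}\quad\hbox{for }j\ge2\,,\qquad\hbox{where } w_*=\max(K-2\eta,\,3\eta-K)<K-\eta\,.
\end{equation}
Also $e_1\le w_*$ and $|e_1-\eta|\le w_*$. By (\ref{L1}), for small $\tau_0$ the functions $F_0$ and $F_*$ are positive on the imaginary axis.
Moreover, $\log F_0(ix)=O(M\tau)$, and $\log|F_*|=O(M\tau)$ in the strip $|\re v|\le w_*/2$.

For $K=\infty$ the index $*$ occurs only through the expressions $F_*(v\pm(K-r)/2)$ with $r\ge2\eta$. These are to be read as
$\Lambda_1(v\mp r/2)$, and the strip of $F_*$ is to be read as the region $|\re v|\ge\eta$ for $\Lambda_1$.

\begin{theor}\label{zero}
Let $|\tau|\le\tau_0$ and $j\ge1$. Then $F_j$ is holomorphic and has no zeros in the strip $|\re v|\le w_j/2$. In this strip
$F_j(-\bar v)=\overline{F_j(v)}$ and
\begin{equation}\label{stripb}
\big|\log|F_j(v)|-\log\chi_{N_j}\big|\le CM|\tau|\,,
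\end{equation}
with $C$ independent of $j$ and $M$.
\end{theor}

\pf The poles of $F_j$ satisfy $|\re v|\ge(K-e_j)/2$, or $|\re v|=N_j\eta/2$ if $K=\infty$. They lie outside the strip because
$e_j+w_j<K$ and $N_j\geq2$. The symmetry holds because $F_j$ is real on the imaginary axis. Thus (\ref{Fsys}) gives
\begin{equation}\label{Fmod}
\big|F_j(ix\pm w_j/2)\big|^2=F_{j+1}(ix)F_{j''}(ix)+\big|F_{j'}(ix+e_j/2)\big|^2\,.
\end{equation}
The right side is positive by Proposition \ref{pos}. So no zero of $F_j$ lies on the boundary of the strip, for any $|\tau|\le\tau_0$.

Either $F_j$ is $i\pi$-periodic, or it tends uniformly to $\chi_{N_j}$ at both ends of the strip. By the argument principle the number
of zeros in the strip, counted per period in the periodic cases, does not depend on $\tau$. At $\tau=0$ it is zero.

Finally, take $C$ large enough for (\ref{posb}) and for the bounds on $F_0$ and $F_*$. We have $\chi_n^2=\chi_{n+m}\chi_{n-m}+\chi_m^2$.
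If (\ref{stripb}) holds for $j'$, then (\ref{Fmod}) gives it for $j$ on the boundary, with the same constant. The maximum principle extends it
to the interior. $\blacksquare$

\section{Takahashi-Suzuki equations and the free energy}

\subsection{An equivalent form of the equations}

For a bounded harmonic function $f$ on a vertical strip, continuous up to the boundary, write $f^r(x)=f(r/2+ix)$. Call $f$
even if $f^{-r}=f^r$. The Poisson formula gives
\begin{equation}\label{Poi}
2f^r=Q_{0,w}(f^{r+w}+f^{r-w})\,,\qquad\hbox{and}\qquad f^r=Q_{r,w}f^w\quad\hbox{for even }f\,.
\end{equation}

\begin{lemma}\label{lin}
Let $f_j$, $j\in\{*,1,2,\dots\}$, be even bounded harmonic functions on $|\re v|\le w_j/2$, and let $f_0^0$ be a function on $\mathbb R$. Put
\begin{equation}\label{Lf}
\mL_j=2f_j^{w_j}-2f_{j'}^{e_j}\,,\qquad \varphi=f_0^0-2f_*^{e_1}+Q_{0,\eta}f_*^{e_1-\eta}\,.
\end{equation}
Then the right side of (\ref{TS}) is equal to $f_{j+1}^0+f_{j''}^0-2f_{j'}^{e_j}$.
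\end{lemma}

\pf Write $w=w_j$ and $e=e_j$. The last expression equals $I_j+I'_j$, where $I'_j=f_{j+1}^0-Q_{0,w}f_{j'}^{e-w}$. Here
$I_1=\varphi$. For $j\ge2$, formulae (\ref{nest}) and (\ref{Poi}) give
$$I_j=Q_{0,w}\big(f_{j''}^w-f_{j'}^{e+w}\big)\,.$$
If $j-1$ is not turning, then $j''=j-1$, $j'=(j-1)'$, $w=w_{j-1}$ and $e+w=e_{j-1}$. Hence $I_j=s_w*\mL_{j-1}$. If $j-1$ is turning, then
$j'=j-1$, $j''=(j-1)'$, $w=e_{j-1}$ and $e+w=w_{j-1}$. Hence $I_j=-s_w*\mL_{j-1}$.

In the same way $I'_j=s_w*\mL_{j+1}$ if $j$ is not turning. If $j$ is turning, then
$$
f_{j+1}^0=Q_{0,e}\big(\tfrac12\mL_{j+1}+f_j^{w-e}\big)=s_e*\mL_{j+1}+Q_{0,e}Q_{w-e,w}\big(\tfrac12\mL_j+f_{j'}^e\big)\,.
$$
Since $Q_{0,e}Q_{w-e,w}f_{j'}^e=Q_{w-e,w}f_{j'}^0=Q_{0,w}f_{j'}^{w-e}$, we obtain $I'_j=s_e*\mL_{j+1}+d_j*\mL_j$. $\blacksquare$

To any solution of (\ref{TS}) we associate the functions
\begin{equation}\label{assoc}
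f_*=0\,,\qquad f_0^0=\varphi\,,\qquad f_j^r=Q_{r,w_j}\big(\tfrac12\mL_j+f_{j'}^{e_j}\big)\,.
\end{equation}
Lemma \ref{lin} and the identity $e^{\mL_j}=Y_j+1$ give
\begin{equation}\label{fsys}
\log Y_j=f_{j+1}^0+f_{j''}^0-2f_{j'}^{e_j}\,,\qquad
\exp\big(2f_j^{w_j}\big)=\exp\big(f_{j+1}^0+f_{j''}^0\big)+\exp\big(2f_{j'}^{e_j}\big)\,.
\end{equation}
Unlike (\ref{TS}), the second relation is monotone in all the unknowns.

\subsection{Comparison of solutions}

\begin{predl}\label{comp}
Let $Y$ and $\tilde Y$ solve (\ref{TS})--(\ref{bc}) with the same $h$ and with continuous, possibly unbounded, sources
$\varphi\le\tilde\varphi+\delta$, where $\delta\ge0$ is a constant. Then the associated functions satisfy $f_j\le\tilde f_j+\delta$
for all $j$. In particular, both $|\mL_j-\tilde\mL_j|$ and $|\log Y_j-\log\tilde Y_j|$ are bounded by $4\sup|\varphi-\tilde\varphi|$.
\end{predl}

\pf By (\ref{assoc}), we have $\|f_j-\tilde f_j\|\le\frac12\|\mL_j-\tilde\mL_j\|+\|f_{j'}-\tilde f_{j'}\|$ in the supremum norm.
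Since $N_j=n_j+N_{j'}$, condition (\ref{bc}) implies $\|f_j-\tilde f_j\|=o(N_j)$.

Put $\Delta_j=\max\big(0,\sup(f_j-\tilde f_j)-\delta\big)$, so that $\Delta_*=\Delta_0=0$. Relation (\ref{fsys}) and the maximum
principle give
\begin{equation}\label{maxp}
2\Delta_j\le\max\big(\Delta_{j+1}+\Delta_{j''},\,2\Delta_{j'}\big)\,.
\end{equation}
Let $c_j=\Delta_j-\Delta_{j'}-\Delta_{j''}$. If $c_j>0$, then $\Delta_j>\Delta_{j'}$, so (\ref{maxp}) forces
$\Delta_{j+1}\ge2\Delta_j-\Delta_{j''}$. The parents of $j+1$ are $j$ and $j'$, hence $c_{j+1}\ge c_j$.

Suppose that $j_0$ is the first index with $c=\Delta_{j_0}>0$. Then $c_j\ge c$ for $j\ge j_0$, that is,
$$\Delta_j+c\ge(\Delta_{j'}+c)+(\Delta_{j''}+c)\,.$$
As $N_j=N_{j'}+N_{j''}$, induction gives $\Delta_j+c\ge cN_j/N_{j_0}$ for all $j$. This contradicts $\Delta_j=o(N_j)$. The last
claim follows from (\ref{Lf}) and (\ref{fsys}). $\blacksquare$

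\subsection{The free energy}

\begin{theor}\label{main}
Consider any of the four cases of Section 1, with $0<\eta<K/2$. Let $\beta$ and $h$ be real, with $h=0$ in the XYZ case. Then
the system (\ref{TS})--(\ref{bc}) with $\varphi=-\beta\varepsilon$ has exactly one solution, and $p(\beta,h)$ is given by (\ref{answer}).
\end{theor}

\pf Uniqueness follows from Proposition \ref{comp}. Let $M$ be large and $\tau=\beta/2M$. By Theorem \ref{zero}, Lemma \ref{lin}
applies to the functions $f_j=\log|F_j|$. Put
$$
Y_j^{(M)}(x)=\frac{F_{j+1}(ix)F_{j''}(ix)}{|F_{j'}(ix+e_j/2)|^2}\,.
$$
By (\ref{Fmod}), the function $\mL_j$ in (\ref{Lf}) equals $\log(1+Y_j^{(M)})$. Therefore $Y^{(M)}$ solves (\ref{TS}) with the source
$\varphi_M$ given by (\ref{Lf}).

For $n>m$ we have $e^{|h|(n-m)}\le\chi_n/\chi_m\le(n/m)\,e^{|h|(n-m)}$. So (\ref{stripb}) gives
\begin{equation}\label{unif}
\big|\log(1+Y_j^{(M)})-2|h|n_j\big|\le2\log(1+n_j)+2C|\beta|
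\end{equation}
uniformly in $M$. In particular (\ref{bc}) holds.

Next we compute the source. By (\ref{L1}), for $m=0,2,3$ and uniformly in $x$,
\begin{equation}\label{exp}
\log|\Lambda_1(m\eta/2+ix)|=-\frac\beta2\big(\rho_{m+1}(x)-\rho_{m-1}(x)\big)+O(1/M)\,,\qquad\rho_{-1}=-\rho_1\,.
\end{equation}
The three values of $m$ correspond to $f_0^0$, $f_*^{e_1}$ and $f_*^{e_1-\eta}$. The function $\re([u]'/[u])$ is harmonic for
$0<\re u<K$. Its boundary value at $\re u=+0$ is the measure $\pi\sum_m\delta(x-x_m)$. Since $2\eta<K$, formula (\ref{Poi}) yields
$$\rho_3=s_\eta*(\rho_2+\rho_4)\,,\qquad \rho_1=s_\eta*\rho_2+\varepsilon/2\,.$$
It follows that, uniformly in $x$,
$$
\varphi_M\to\beta\big(-2\rho_1+\rho_3-s_\eta*(\rho_4-\rho_2)\big)=-2\beta(\rho_1-s_\eta*\rho_2)=-\beta\varepsilon\,.
$$
By Proposition \ref{comp}, each $\log Y_j^{(M)}$ converges uniformly. The limit solves (\ref{TS}) with $\varphi=-\beta\varepsilon$, and it
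satisfies (\ref{bc}) by (\ref{unif}).

Finally, $F_1=\Lambda_2$, and so
$$
\tfrac12\log\big(\Lambda_2(\tau)\Lambda_2(-\tau)\big)=f_1^{2\tau}(0)=
\Big(Q_{2\tau,\eta}\big(\tfrac12\log(1+Y_1^{(M)})+f_*^{e_1}\big)\Big)(0)\,.
$$
The kernel of $Q_{2\tau,\eta}$ tends to $2s_\eta$ in $L^1$. Proposition \ref{trot} and (\ref{exp}) with $m=2$ now give (\ref{answer}).
$\blacksquare$

\paragraph{Example 1.} For rational $K/\eta$ the system reduces to a finite one, as predicted in \cite{TS,KSS}. In this case $e_J=0$
for some $J\ge2$, the index $J-1$ is not turning, and $w_j=0$ for $j>J$. Use the functions (\ref{assoc}). Put $X_0=\exp f_{J'}^0$,
$X_i=\exp f_{J+i}^0$ for $i\ge1$, and $D=\exp(2f_J^{w_J})$. Then (\ref{fsys}) gives the pointwise relations
$$X_i^2=X_{i+1}X_{i-1}+D\quad(i\ge1)\,,\qquad D=X_1\exp f^0_{J-1}+X_0^2\,.$$
The first of them shows that $(X_{i+1}+X_{i-1})/X_i$ is independent of $i$. By positivity and (\ref{bc}), this ratio equals $2\cosh(N_Jh)$.
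Comparing the two expressions for $D$, we find $X_1=\exp f_{J-1}^0+2\cosh(N_Jh)X_0$. Also
$f_{J-1}^0-f_{J'}^0=s_{w_J}*\mL_{J-1}$. Hence the equations (\ref{TS}) with $j<J$ are closed by
\begin{equation}
Y_J=Z^2+2\cosh(N_Jh)\,Z\,,\qquad \log Z=s_{w_J}*\log(1+Y_{J-1})\,.
\end{equation}

\paragraph{Example 2.} Take $[u]=u$, $\eta=1$ and $h=0$, so that $H_L=\sum_jP_{j,j+1}$ is the isotropic antiferromagnet. Then
\begin{equation}\label{c1}
p(\beta,0)=\beta\,(2\log2-1)+\frac1{6\beta}+o(1/\beta)\,,\qquad\beta\to+\infty\,.
\end{equation}
This is the conformal prediction \cite{Aff} for central charge $1$. Proposition \ref{comp} supplies the estimates needed in the
usual dilogarithm calculation (see, for example, \cite{KR}).

Here $s_1(x)=1/(2\cosh\pi x)$, $\varepsilon=2\pi s_1$ and $\int s_1(\rho_1-\rho_3)\,dx=2\log2-1$. The constants $e^{f_j}=j+\theta$
solve (\ref{fsys}) with the source $\log\theta$. Comparison with them gives, for $\beta\ge0$,
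\begin{equation}\label{sand}
2\log j\le\mL_j\le2\log(j+1)\,,\qquad Y_1\le3e^{-\beta\varepsilon}\,.
\end{equation}
Shift $x$ by $\pi^{-1}\log(2\pi\beta)$. By the Arzel\`a-Ascoli theorem, any sequence $\beta\to\infty$ has a subsequence along which the
shifted functions converge to a solution with the source $-e^{-\pi x}$. From now on $Y_j$ and $\mL_j$ denote this limit. The original
solution is even by uniqueness. So, by (\ref{sand}) and dominated convergence, the last term of (\ref{answer}) is
$(I+o(1))/\pi\beta$, where $I=\int e^{-\pi x}\mL_1\,dx$.

Comparing the limit with its translates shows that each $\mL_j$ is nondecreasing. Its values at $-\infty$ and $+\infty$ solve the
constant equations with $\theta=0$ and $\theta=1$ and obey (\ref{sand}). As in Example 1, they are determined by these conditions,
and $Y_j$ runs from $j^2-1$ to $(j+1)^2-1$. Therefore, as $J\to\infty$,
$$
\sum_{j=1}^J\int\big(\mL_j\,d\log Y_j-\log Y_j\,d\mL_j\big)=\int_0^{(J+1)^2-1}\Big(\frac{\log(1+y)}y-\frac{\log y}{1+y}\Big)dy\to\frac{\pi^2}3\,.
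$$
Substitute (\ref{TS}) into the left side. The terms coupling $j$ and $j+1\le J$ cancel because $s_1$ is even. The term containing $\mL_{J+1}$
is $O(J^{-1}\log J)$ by (\ref{sand}) and monotonicity. The source contributes $2\pi I$ after integration by parts. Thus $I=\pi/6$ for
every subsequence, which proves (\ref{c1}).

\section{Appendix: properties of the $R$-matrix}
\renewcommand{\theequation}{A.\arabic{equation}}

The facts below are standard \cite{Bbook,TF}. In terms of Jacobi theta functions with the nome $e^{-2K}$,
$$
\vartheta_0(u)=e^{-u^2/2K}\theta_4(iu)\,,\qquad\vartheta_1(u)=-ie^{-u^2/2K}\theta_1(iu)\,,\qquad
\br u={\rm const}\cdot e^{-u^2/K}\theta_2(iu)\theta_3(iu)\,.
$$
The Gaussian factors cancel in (\ref{irf}), (\ref{W}) and (\ref{A1}), which then take their usual form. The function $\vartheta_0$ is even and
positive on $(-K,K)$. The function $\vartheta_1$ is odd and positive on $(0,2K)$. The zeros of $[u]$ form the lattice $K\mZ+i\pi\mZ$.
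We have $[u+K]=-[u]$, and $e^{u^2/K}[u]$ changes sign under $u\to u+i\pi$.

In all four cases $R(u)$ satisfies the quantum Yang-Baxter equation. It is a symmetric matrix, is real for real $u$, and commutes with
$P$, $\sigma^y\otimes\sigma^y$ and $\sigma^z\otimes\sigma^z$. Moreover, $R(0)=[\eta]P$ and
\begin{equation}\label{A1}
R(u)R(-u)=[\eta+u][\eta-u]\,,\qquad R_{12}(u)^{t_2}=-\sigma_2^yR_{12}(-u-\eta)\sigma_2^y\,.
\end{equation}
In the XYZ case, with $\tilde R(u)=e^{(u+\eta/2)^2/K}R(u)$,
\begin{equation}\label{A2}
R(u+K)=-\sigma^y_2R(u)\sigma^y_2\,,\qquad\tilde R(u+i\pi)=-\sigma^z_2\tilde R(u)\sigma^z_2\,.
\end{equation}
The shifts $u\to u+\pi$ in the $\sin$ case and $u\to u+i\pi$ in the $\sinh$ case both send $R$ to $-\sigma_2^zR\sigma_2^z$.

The couplings in (\ref{H}) satisfy $J_x:J_y:J_z=1:1:\Delta$ with $\Delta=\cos\eta$, $\cosh\eta$ or $1$ in the six-vertex cases. In the XYZ case
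\begin{equation}
J_x:J_y:J_z=(1+r):(1-r):\sqrt{(1+r/{\sf k})(1+r{\sf k})}\,,\qquad r=\vartheta_1(\eta)^2/\vartheta_0(\eta)^2\,,
\end{equation}
where $\sf k$ is the elliptic modulus. For $0<\eta<K/2$ the pair $(r,{\sf k})$ runs over $(0,1)^2$. This gives all ratios with $J_z>J_x>J_y>0$.

\end{document}
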